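\documentclass[10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\NN}{\mathcal N}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\pr}{pr}

\title[Ellipticity up to finite covers]{Algebraic ellipticity of rationally connected varieties up to finite covers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Algebraic ellipticity, algebraic spray, rational connectedness, comb, algebraic approximation, retract rationality}

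\begin{document}

\begin{abstract}
We prove that every smooth projective rationally connected variety in characteristic zero carries a dominating family of algebraic sprays over a finite flat cover, whose degree can be taken prime to any given integer. This answers Gromov's question on the ellipticity of unirational varieties up to covers of coprime degrees. It also yields an algebraic Oka--Weil theorem, up to such covers, for sources of arbitrary dimension. We further prove a converse to Banecki's theorem: a smooth projective variety is retract rational if and only if it is $\A^1$-connected and all smooth projective varieties stably birational to it are algebraically elliptic.
\end{abstract}

\maketitle

\section{Introduction}

The ground field $k$ is algebraically closed of characteristic zero. Let $X$ be a smooth variety and $f\colon Y\to X$ a morphism. A \emph{spray over $f$} consists of a vector bundle $E$ on $Y$ and a morphism $s\colon E\to X$ that agrees with $f$ on the zero section. Its derivative along the fibers is a homomorphism $E\to f^*T_X$, which we call the \emph{velocity} of $s$. A finite family of sprays is \emph{dominating} if the images of the velocities span $f^*T_X$ at every point. Following Gromov \cite{Gro}, one calls $X$ \emph{algebraically elliptic} if there is a dominating spray over the identity of $X$. By Gromov's localization lemma and \cite{KZsub}, it is enough to have dominating families of sprays $U\times\A^1\to X$ over the members $U$ of an open covering.

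Algebraic ellipticity implies unirationality. Gromov asked whether the converse holds for smooth complete varieties, and whether ellipticity is a birational invariant. The first question has also been posed for rationally connected varieties; see \cite[Sections~4.1--4.2]{Zai}. Banecki \cite{Ban} proved that smooth projective retract rational varieties are elliptic; see also \cite{Kal}. Further examples have been found one family at a time. They include cubic hypersurfaces, by Kaliman and Zaidenberg \cite{KZcubic}, quartic double spaces, by Dvorsky, Kaliman and Zaidenberg \cite{DKZ}, and some other Fano threefolds \cite{DKZ2,Zai2}. The existence of a spray dominating at a general point is a birational invariant \cite{KM}. In the holomorphic category, all projective rationally connected manifolds are now known to be Oka \cite{ADGWX}.

We construct algebraic sprays at every point of every smooth projective rationally connected variety, at the cost of a finite base change of controlled degree. By a \emph{cover} we mean a finite flat morphism of constant positive degree. Its source may be reducible.

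\begin{theorem}\label{thm:main}
Let $X$ be a smooth projective rationally connected variety of positive dimension, and let $Z\subset X$ be closed of codimension at least two, possibly empty. Let $\xi_1,\dots,\xi_r$ be vector fields regular near a point $x_0\in X\setminus Z$. For every sufficiently large integer $d$ there are an open neighborhood $U$ of $x_0$, an \'etale cover $\pi\colon U'\to U$ of degree $d$, and morphisms
\[
 s_i\colon U'\times\PP^1\longrightarrow X\setminus Z,\qquad
 s_i(z,0)=\pi(z),\qquad \partial_t s_i(z,0)=\xi_i(\pi(z)),
\]
such that all the curves $s_i(z,\cdot)$ are very free.
\end{theorem}

Call a smooth variety \emph{elliptic up to covers} if, for every $m\ge1$, each point has a neighborhood $U$ with an \'etale cover $U'\to U$ of degree prime to $m$ and sprays on $U'\times\A^1$ whose velocities are pullbacks of vector fields generating $T_U$. For covers of degree one this is algebraic ellipticity.

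\begin{corollary}\label{cor:equiv}
For a smooth projective variety $X$ of positive dimension the following are equivalent.
\begin{itemize}
\item[(a)] $X$ is rationally connected.
\item[(b)] $X$ is elliptic up to covers.
\item[(c)] For every $m\ge1$ there is a dominating family of rank-one sprays over a cover $X'\to X$ of degree prime to $m$.
\item[(d)] There is a dominating family of sprays over some cover of $X$.
\end{itemize}
In this case the complement of any closed subset of codimension at least two is also elliptic up to covers. So is the punctured cone $(L^{-1})^\times$ of any ample line bundle $L$.
\end{corollary}

Thus, for smooth projective varieties, ellipticity up to covers follows from unirationality. It is a birational and a deformation invariant, and it descends along dominant rational maps.

Over $\CC$, algebraic ellipticity is equivalent to an approximation property for maps from affine varieties \cite{For,LT}. Its counterpart up to covers holds for all rationally connected manifolds. We call two morphisms $S\to X$ \emph{algebraically homotopic} if they are joined by a finite chain of morphisms $S\times\A^1\to X$.

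\begin{theorem}\label{thm:approx}
Let $X$ be a smooth projective rationally connected complex variety with a Riemannian distance function. Let $S$ be an affine variety and $K\subset S$ a holomorphically convex compact set. Let $f_t$, $t\in[0,1]$, be a homotopy of holomorphic maps from a neighborhood of $K$ to $X$, where $f_0$ is the restriction of a morphism $S\to X$. For all $\varepsilon>0$ and $m\ge1$ there are a cover $\pi\colon S'\to S$ of degree prime to $m$ and a morphism $F\colon S'\to X$, algebraically homotopic to $f_0\circ\pi$, such that
\[
 \operatorname{dist}\bigl(F(z),f_1(\pi(z))\bigr)<\varepsilon
 \qquad\text{for every } z\in\pi^{-1}(K).
\]
Conversely, a smooth projective variety with this property is rationally connected.
\end{theorem}

The approximation holds on all sheets of the cover. For smooth curves $S$, Du, Guo and Xie \cite{DGX} obtain approximation by morphisms without a cover. In dimension $\dim X$, approximation without a cover would force $X$ to be unirational.

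We do not obtain covers of degree one, and Gromov's original questions remain open. The next theorem shows what an affirmative answer would entail. A smooth projective variety $X$ is \emph{$\A^1$-connected} if, for every finitely generated field $F/k$, any two points of $X(F)$ are joined by a chain of morphisms $\PP^1_F\to X$; see \cite{AM}.

\begin{theorem}\label{thm:retract}
A smooth projective variety $X$ is retract rational if and only if it is $\A^1$-connected and every smooth projective variety stably birational to $X$ is algebraically elliptic.
\end{theorem}

To our knowledge, it is open whether $\A^1$-connectedness implies retract rationality. An affirmative answer to Gromov's first question would prove this for unirational varieties. Birational invariance of ellipticity would prove it for elliptic ones.

The closest earlier work to Theorem~\ref{thm:main} is Koll\'ar's construction \cite{Kol99} of very free curves over large fields. He smooths a comb, as in \cite{KMM}, whose handle is contracted and whose teeth are Galois conjugate. Applied over $k(X)$, this produces curves over covers of some dense open subset of $X$. The difficulty is to reach a prescribed point $x_0$. Very free curves exist over an \'etale neighborhood of $x_0$, but their conjugates degenerate at $x_0$. Moreover, a smooth surjective morphism to a local scheme need not have any finite multisection; cf.\ \cite[Section~6.7]{BLR} and \cite{GLL}.

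We attach all the conjugate curves to the handle, choosing the position and the smoothing parameter of each tooth to vanish to high order where that tooth degenerates. The far end of the smoothed curve is then regular everywhere and moves in all directions. Next we exchange the two ends. When the far end is held at $x_0$, the near end can be chosen general, and then no tooth degenerates. This exchange plays the role of the involution in \cite{KZcubic,DKZ}.

Section~\ref{sec:criterion} contains a criterion for the existence of finite \'etale multisections and a rescaling lemma. Theorem~\ref{thm:main} is proved in Section~\ref{sec:combs}, Corollary~\ref{cor:equiv} and Theorem~\ref{thm:approx} in Section~\ref{sec:global}, and Theorem~\ref{thm:retract} in Section~\ref{sec:retract}.

\section{A multisection criterion}\label{sec:criterion}

Let $R$ be the local ring of a smooth variety at a closed point. The closed fiber of an $R$-scheme $N$ is denoted by $N_0$. The next proposition rests on the semiampleness of a horizontal divisor on a relative curve, as in \cite[Section~6.7]{BLR}.

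\begin{proposition}\label{prop:move}
Let $N$ be an affine $R$-scheme of finite type and $w\colon N\to\A^r_R$, $r\ge1$, a flat quasi-finite $R$-morphism. Suppose that $T=w^{-1}(0)$ is finite over $R$ of degree $e>0$, and that $N_0$ is generically reduced. Let $N^\circ\subset N$ be an open subset containing the generic points of $N_0$. Then for every large $l$ there is a finite \'etale $R$-algebra $R'$ of degree $le$ with $N^\circ(R')\ne\varnothing$.
\end{proposition}

\begin{proof}
The scheme $N_0$ has pure dimension $r$. Its points that lie outside $N^\circ$, or at which $w|_{N_0}$ is not \'etale, are mapped into a hypersurface of $\A^r_k$. Choose a line through the origin not contained in this hypersurface, and replace $N$ by the inverse image of the line. The hypotheses persist, and now $r=1$.

By Zariski's main theorem, $N$ is open in a scheme $\overline N$ finite over $\PP^1_R$. Being finite over $R$, the subscheme $T$ is closed in $\overline N$. It is an effective Cartier divisor, with equation $w$ on $N$. Since $T$ is affine, the maps
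\[
 H^1\bigl(\overline N,\OO((l-1)T)\bigr)\longrightarrow H^1\bigl(\overline N,\OO(lT)\bigr)
\]
are surjective. These are finite $R$-modules, so the maps are bijective for large $l$. For such $l$, the generator $w^{-l}$ of $\OO(lT)|_T$ lifts to a global section of $\OO(lT)$. Together with the section $1$, it defines a proper morphism
\[
 f\colon\overline N\longrightarrow\PP^1_R,\qquad f^{-1}(\infty)=lT.
\]

Near $T$, the scheme $\overline N$ is flat over $R$ and $1/f$ is a unit times $w^l$. As $w$ is a nonzerodivisor on $N_0$, the map $f$ is flat at the closed points of $T$. Hence the point $\infty$ of the closed fiber has an open neighborhood $W\subset\PP^1_R$ such that $f^{-1}(W)$ lies in $N$ and is finite flat of degree $le$ over $W$. The induced map of closed fibers is generically \'etale, because $N_0$ is generically reduced. So its fiber over a general $c\in k$ is reduced and lies in $N^\circ$.

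Since $R$ is local, the constant section $c$ lies in $W$. Its inverse image is finite \'etale of degree $le$ over $R$. It is contained in $N^\circ$, because its closed points are.
\end{proof}

\begin{corollary}\label{cor:move}
Let $N$ be a smooth $R$-scheme with a section $\sigma$. Suppose that an open subset $N^\circ\subset N$ meets the component of $N_0$ through $\sigma$. Then for every large $d$ there is a finite \'etale $R$-algebra $R'$ of degree $d$ with $N^\circ(R')\ne\varnothing$.
\end{corollary}

\begin{proof}
Multiplying by $\A^1$, we may assume that the relative dimension $r$ is positive. Shrink $N$ around $\sigma$ so that $N$ is affine, $N_0$ is irreducible, and there is an \'etale map $w\colon N\to\A^r_R$ with $w^{-1}(0)=\sigma$. Proposition~\ref{prop:move} applies with $e=1$.
\end{proof}

The following form of Hensel's lemma with denominators is in the spirit of Eisenstein's theorem and of \cite{Elk}. We write $S_\rho=S[1/\rho]$.

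\begin{lemma}\label{lem:rescale}
Let $S$ be a Noetherian ring, $\fa\subset S$ an ideal, and $\rho\in S$. Let $H$ be a smooth quasiprojective $S_\rho$-scheme and $\bar h\in H(S_\rho/\fa S_\rho)$. Let $F_1,\dots,F_q\in\OO(H)$, and suppose that $F_j(\bar h)$ is the class of an element $f_j\in S$. Then every large integer $\mu$ has the following property.

Let $(S',\fb)$ be a henselian pair and $\alpha\colon S\to S'$ a homomorphism such that $\rho'=\alpha(\rho)$ is a nonzerodivisor and $\alpha(\fa)\subset\rho'^{\mu}\fb$. Then there is $h\in H(S'_{\rho'})$, congruent to $\bar h$ modulo $\alpha(\fa)$, with
\[
 F_j(h)\in\alpha(f_j)+\fb\qquad(1\le j\le q).
\]
\end{lemma}

\begin{proof}
Replacing $H$ by an affine torsor under a vector bundle on $H$ \cite{Jou}, we may assume that $H$ is affine. By smoothness, $\bar h$ lifts to a point $h_E\in H(E)$, where $E$ is an \'etale $S_\rho$-algebra with $E/\fa E=S_\rho/\fa S_\rho$; see \cite[Tag~07M7]{Sta}. Choose algebra generators $z_1,\dots,z_p$ of $E$ lying in $\fa E$. There are polynomials $\Phi_i,G_j\in\fa S_\rho[Z]$ such that
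\[
 z_i=\Phi_i(z),\qquad F_j(h_E)=f_j+G_j(z).
\]
The surjection from $E'=S_\rho[Z]/(Z-\Phi(Z))$ to $E$ is bijective modulo $\fa$. Since $E$ is flat, its kernel $J$ satisfies $J=\fa J$. So $J$ is annihilated by $1+\Psi$ for some $\Psi\in\fa S_\rho[Z]$.

Let $\mu$ be so large that $\rho^\mu\Phi_i$, $\rho^\mu G_j$ and $\rho^\mu\Psi$ come from $\fa S[Z]$. After applying $\alpha$, the polynomials $\Phi_i,G_j,\Psi$ have coefficients in $\fb$. By Hensel's lemma, the system $Z=\Phi(Z)$ has a solution in $\fb$. At this solution $1+\Psi$ is a unit. The resulting homomorphism $E'\to S'_{\rho'}$ therefore factors through $E$, and we take for $h$ the image of $h_E$.
\end{proof}

\section{Combs on rationally connected varieties}\label{sec:combs}

In this section, up to the proof of Theorem~\ref{thm:main}, $X$ is a smooth quasiprojective variety of dimension $n\ge1$. We fix a point $x_0$ lying on a very free curve and put $R=\OO_{X,x_0}$.

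Let $M$ be the scheme of very free morphisms $c\colon\PP^1\to X$, that is, those with $c^*T_X$ ample. The map $c\mapsto(c(0),c'(0))$ from $M$ to the tangent bundle of $X$ is smooth \cite[II.3.5]{Kol}. For $x\in X(A)$, a \emph{very free curve through $x$} is a point $c\in M(A)$ with $c(0)=x$. Its \emph{velocity} is $c'(0)$.

Let $A$ be a $k$-algebra and $P\in A[u]$ a monic polynomial of degree $e$ such that $P(0)$ and the discriminant of $P$ are units. For $Q\in A[u]$ of degree less than $e$, let
\[
 C(P,Q)=\{P(u)z=Q(u)\}\subset\PP^1_u\times\PP^1_z\times\Spec A
\]
be the corresponding divisor of bidegree $(e,1)$. It is flat over $A$. A geometric fiber consists of the graph of $Q/P$, called the \emph{handle}, and of the lines $u=a$ over the common roots $a$ of $P$ and $Q$, called the \emph{teeth}. Where $P$ and $Q$ are coprime, $u$ identifies the curve with $\PP^1$. The equation $u=b$ defines a smooth section if $b=\infty$ or $P(b)$ is a unit. We write $\gamma(b)$ for the value of a map $\gamma$ on this section.

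Call a map $\gamma$ from a geometric fiber to $X$ \emph{good} if $\gamma^*T_X$ is globally generated on every component and ample on at least one. Equivalently, $H^1(\gamma^*T_X(-p))=0$ for one smooth point $p$ on each component, and $H^1(\gamma^*T_X(-p-p'))=0$ for two smooth points on some component; cf.\ \cite[II.7.5]{Kol}. This is an open condition in families. For $x\in X(A)$, the scheme $H(P,Q,x)$ of good maps with $\gamma(0)=x$ is smooth over $A$ by \cite[II.1.7]{Kol}. Like $M$, it is a disjoint union of quasiprojective schemes, of which only finitely many will be involved.

\begin{lemma}\label{lem:first}
Let $P,Q\in k[u]$ be as above, and let $\gamma\colon C(P,\eta Q)\to X$ be a morphism over $k[\eta]/(\eta^2)$. Suppose that $\gamma(0)$ is a constant point $x$ and that the handle of the closed fiber is mapped to $x$. For a root $a$ of $P$, let $v_a\in T_xX$ be the derivative of the tooth $u=a$ at $z=0$, and put $e_a=Q(a)/P'(a)$. Then, away from the roots of $P$,
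\[
 \gamma(u)=x+\eta\sum_a e_a\Bigl(\frac1{u-a}+\frac1a\Bigr)v_a .
\]
\end{lemma}

\begin{proof}
Let $\psi\in\OO_{X,x}$. Away from the roots we have $\psi\circ\gamma=\psi(x)+\eta\chi(u)$, with $\chi$ regular and $\chi(0)=0$. At the node $(a,0)$ we can write $\psi\circ\gamma=\psi(x)+zg+\eta g'$, where $g,g'$ are regular and $g(a,0)=d\psi(v_a)$. Substituting $z=\eta Q/P$ shows that $\chi$ has at most a simple pole at $a$, with residue $e_a\,d\psi(v_a)$. These conditions determine $\chi$.
\end{proof}

The next proposition is the main step.

\begin{proposition}\label{prop:key}
There are a nonzero finite \'etale $R$-algebra $R'$ and a very free curve through the tautological point of $X(R')$.
\end{proposition}

\begin{proof}
\emph{Step 1. Conjugate curves.}
There are $n$ very free curves through $x_0$ with independent velocities. Since $M\to X$ is smooth, they extend over a standard \'etale algebra $(R[\theta]/G)_g$. Here $G$ is monic, and the given curves lie over a root $\theta_0\in k$ of its reduction with $g(\theta_0)\ne0$. As $R$ is normal, we may replace $G$ by its irreducible factor having the root $\theta_0$.

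The universal splitting algebra of $G$ is finite flat and generically \'etale over $R$. For each root $\theta$ of $G$ in this algebra, $g(\theta)$ is a nonzerodivisor, and we get $n$ curves after inverting it. At each closed point some root reduces to $\theta_0$.

Spreading out, we obtain an affine neighborhood $U$ of $x_0$ with an \'etale map $\phi\colon U\to\A^n$, a generically \'etale cover
\[
 x\colon B=\Spec A\longrightarrow U,
\]
nonzerodivisors $g_1,\dots,g_N\in A$, and very free curves $c_i$ over $A_{g_i}$ through $x$. Their velocities $v_i$ satisfy
\begin{equation}\label{eq:span}
 \operatorname{span}\{v_i(b): g_i(b)\ne0\}=T_{x_0}X
 \qquad\text{for every }b\in x^{-1}(x_0).
\end{equation}

\smallskip
\emph{Step 2. Letting the curves follow nearby points.}
Let $A\langle t\rangle$ be the henselization of $A[t_1,\dots,t_n]$ along $(t)$. Let $x_t\in U(A\langle t\rangle)$ be the lift of $x$ with $\phi(x_t)=\phi(x)+t$. Apply Lemma~\ref{lem:rescale} to the pullback of $M$ by $x_t$, with $\fa=\fb=(t)$, $\rho=g_i$, $\bar h=c_i$ and $\alpha(t)=g_i^\mu t$. For one $\mu\ge1$ and all $i$, this extends $c_i$ to a very free curve over $A\langle t\rangle_{g_i}$ through the lift of $x$ with coordinates $\phi(x)+g_i^\mu t$.

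Choose general constants $\kappa_i\in k^*$ and put
\[
 a_i=\kappa_ig_i^\mu,\qquad \rho_i=a_i\prod_{j\ne i}(a_i-a_j).
\]
Then $\rho_i(b)\ne0$ whenever $b\in x^{-1}(x_0)$ and $g_i(b)\ne0$. Also $\rho_i$ is nonzero at the generic points of the Cohen--Macaulay scheme $B$, so it is a nonzerodivisor.

For $I\subset\{1,\dots,N\}$, let $S_I$ be the henselization of $A[w_i:i\in I]$ along the ideal $\fm_I$ generated by the variables. Put $\rho_I=\prod_{i\in I}\rho_i$ and $w_I=\prod_{i\in I}w_i$. Call a point $p\in U(S_I)$ \emph{$j$-close} if it is congruent to $x$ both modulo $a_j$ and modulo $\fm_I$. Then $\phi(p)=\phi(x)+g_j^\mu t$ for a unique vector $t$ with entries in $\fm_I$. Substituting this vector gives a very free curve $c_j[p]$ through $p$ over $S_I[1/g_j]$. Its formation commutes with multiplying the variables $w_i$ by elements of $A$, and in particular with setting some of them equal to zero.

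\smallskip
\emph{Step 3. Smoothing the comb.}
Given integers $\nu_i\ge0$, define polynomials $P_I,Q_I$ by
\[
 P_I=\prod_{i\in I}(u-a_i),\qquad
 \frac{Q_I}{P_I}=\sum_{i\in I}\frac{\rho_i^{\nu_i}w_i}{u-a_i},
\]
and let $C_I=C(P_I,Q_I)$ over $S_I[1/\rho_I]$. In this ring the discriminant of $P_I$, the element $P_I(0)$, and the elements $P_I(a_j)$ for $j\notin I$ are units. For $j\in I$, the restriction of $C_I$ to $\{w_j=0\}$ is the union of $C_{I\setminus j}$ and the line $u=a_j$. We parametrize this line by $z-Q_{I\setminus j}(a_j)/P_{I\setminus j}(a_j)$, so that the node is its origin.

We claim that for suitable $\nu_i$ there are morphisms $\gamma_I\colon C_I\to X$ with the following properties.
\begin{itemize}
\item[(i)] $\gamma_\varnothing$ is the constant map $x$. For $I\ne\varnothing$, the map $\gamma_I$ is good and $\gamma_I(0)=x$.
\item[(ii)] The points $\gamma_I(\infty)$ and $\gamma_I(a_j)$, $j\notin I$, come from $U(S_I)$, and $\gamma_I(a_j)$ is $j$-close.
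\item[(iii)] For $j\in I$, the restriction of $\gamma_I$ to $\{w_j=0\}$ is $\gamma_{I\setminus j}$ on $C_{I\setminus j}$ and $c_j[\gamma_{I\setminus j}(a_j)]$ on the line $u=a_j$.
\end{itemize}
These properties are preserved by a substitution $w_i\mapsto\rho_i^{\lambda}w_i$ in all the data, which replaces $\nu_i$ by $\nu_i+\lambda$. We can therefore construct the $\gamma_I$ one at a time, in order of increasing cardinality, making such substitutions as we go.

Suppose that $I\ne\varnothing$ and that all its proper subsets have been treated. Property (iii) prescribes a good map over each hyperplane $\{w_j=0\}$, $j\in I$. Over $\{w_j=w_l=0\}$ the two prescriptions agree. Indeed, with $J=I\setminus\{j,l\}$, both consist of $\gamma_J$ and the teeth $c_j[\gamma_J(a_j)]$ and $c_l[\gamma_J(a_l)]$. For any flat $k[w_i:i\in I]$-algebra $\Lambda$, the sequence
\begin{equation}\label{eq:faces}
 0\longrightarrow\Lambda/(w_I)\longrightarrow\prod_j\Lambda/(w_j)
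 \longrightarrow\prod_{j<l}\Lambda/(w_j,w_l)
\end{equation}
is exact. So the prescriptions glue to a point
\[
 \bar h\in H\bigl(S_I[1/\rho_I]/(w_I)\bigr),
\]
where $H\subset H(P_I,Q_I,x)$ is the open subscheme on which $\gamma(\infty)$ and all $\gamma(a_j)$, $j\notin I$, lie in $U$.

Let $\psi$ run through a finite set of generators of $\OO(U)$, and consider the functions
\begin{equation}\label{eq:functions}
 \psi(\gamma(\infty)),\qquad
 \frac{\psi(\gamma(a_j))-\psi(x)}{a_j}\quad(j\notin I).
\end{equation}
They are regular on $H$, because $H$ is flat over $A$ and the sections $u=0$ and $u=a_j$ coincide modulo $a_j$. By (ii), their values at $\bar h$ have no denominators on any of the hyperplanes. By \eqref{eq:faces}, these values come from $S_I$.

Apply Lemma~\ref{lem:rescale} with $S=S'=S_I$, $\fa=\fb=(w_I)$, $\rho=\rho_I$, the functions \eqref{eq:functions}, and $\alpha(w_i)=\rho_i^\lambda w_i$ for $i\in I$ and large $\lambda$. This is allowed, since $\alpha(w_I)=\rho_I^\lambda w_I$. We get a map $\gamma_I$ satisfying (i) and (iii) for the substituted data, at which the functions \eqref{eq:functions} take values in $S_I$. This gives (ii), the congruence modulo $\fm_I$ being a consequence of (iii). The claim follows.

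\smallskip
\emph{Step 4. Exchanging the ends.}
Take $I=\{1,\dots,N\}$ and $y=\gamma_I(\infty)$. The data descend to an affine scheme $\NN$, \'etale over $B\times\A^N$, in which $\{w=0\}$ is a copy of $B$. Thus we have a morphism $y\colon\NN\to U$ with $y|_B=x$. Over the open set
\[
 \NN^\circ=\{\rho_Iw_I\ne0\}
\]
the polynomials $P_I$ and $Q_I$ are coprime. So over $\NN^\circ$ the map $u\mapsto\gamma_I(1/u)$ is a very free curve through $y$.

Let $b\in x^{-1}(x_0)$ and $g_i(b)\ne0$. By (iii), the restriction of $y$ to the $w_i$-axis is $\gamma_{\{i\}}(\infty)$. The map $\gamma_{\{i\}}$ is defined at $b$, since $\rho_i(b)\ne0$. Lemma~\ref{lem:first} gives
\[
 \frac{\partial y}{\partial w_i}(b)=\frac{\rho_i(b)^{\nu_i}}{a_i(b)}\,v_i(b).
\]
By \eqref{eq:span}, the morphism of smooth $B$-schemes $(\pr_B,y)\colon\NN\to B\times U$ is smooth at $b$. The morphism $(y,w)\colon\NN\to U\times\A^N$ is quasi-finite at $b$. It is also flat there, because its source is Cohen--Macaulay and its target is smooth of the same dimension.

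Now regard $\NN$ as a scheme over $U$ \emph{by means of $y$}, and base change to $R$. Let $\NN'$ be an affine neighborhood of the points $b$ on which the properties just proved hold. Then $w\colon\NN'\to\A^N_R$ is flat and quasi-finite, and $w^{-1}(0)=B\times_U\Spec R$ is finite over $R$.

The closed fiber $\NN'_0$ is smooth over $B$, so its generic points lie over generic points of $B$. Hence it is generically reduced, and $\rho_I$ is nonzero at its generic points. So is $w_I$, by flatness over $\A^N$. Proposition~\ref{prop:move} now gives a finite \'etale $R'$ and an $R'$-point of $\NN^\circ$ whose image under $y$ is the tautological point. The curve at this point is the required one.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \cite[IV.3.9 and II.3.7]{Kol}, some very free curve through $x_0$ avoids $Z$. We may thus replace $X$ by $X\setminus Z$ and use the preceding results. Let $x\in X(R)$ be the tautological point.

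Let $c$ be a very free curve through $x$ over a finite \'etale $R$-algebra $R'$ of degree $e>0$. Write $R'=R[u]/(P)$, with $P$ monic and $P(0)$ a unit. Let $Q$ be the universal polynomial of degree less than $e$ over $\A^e_R$, and put $H=H(P,Q,x)$. This scheme is smooth over $\A^e_R$. It has an $R$-point $\sigma$ over $Q=0$, namely the map on
\[
 C(P,0)=\PP^1_R\cup\PP^1_{R'}
\]
equal to $x$ on the handle and to $c$ on the teeth. Let $H^\circ\subset H$ be the locus where $P$ and $Q$ are coprime. It is the product of $M\times_X\Spec R$ and an open subset of $\A^e_R$. It meets the component $H_\sigma$ of the closed fiber through $\sigma$. Consequently the map $\delta\colon\gamma\mapsto\partial_u\gamma(0)$ restricts to a dominant map $H_\sigma\to T_{x_0}X$.

We first improve $c$. Apply Corollary~\ref{cor:move} to the $(n+1)$st fiber power of $H$ over $R$, and to the open set of tuples in $H^\circ$ of which any $n$ have independent velocities. This gives $n+1$ such curves over a finite \'etale algebra $R''$. Replace $R'$ by $(R'')^{n+1}$ and $c$ by these curves, and form $P$, $H$ and $\sigma$ again. Now the velocities $v_a$ of the teeth over the closed point span $T_{x_0}X$ even after any one of them is omitted.

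For a vector field $\xi$ regular at $x_0$, set
\[
 N_\xi=\{(\gamma,\tau)\in H\times\A^1:\delta(\gamma)=\tau\xi\}.
\]
It contains the section $(\sigma,0)$. On the closed fiber, the functions $e_a=Q(a)/P'(a)$ are linear coordinates on $\A^e$. By Lemma~\ref{lem:first}, the differential of $\tau\xi-\delta$ on the closed fiber at $(\sigma,0)$ is
\[
 \xi(x_0)\,d\tau+\sum_a a^{-2}v_a\,de_a .
\]
The forms $d\tau$ and $de_a$ are independent. By the spanning property, this differential is surjective, and neither $d\tau$ nor any $de_a$ vanishes on its kernel. Hence $N_\xi$ is smooth over $R$ along the section. The open subset $\{\gamma\in H^\circ,\ \tau\ne0\}$ meets the component of its closed fiber through the section. On this subset, $t\mapsto\gamma(t/\tau)$ is a very free curve through $x$ with velocity $\xi$.

It remains to apply Corollary~\ref{cor:move} to the fiber product of the smooth loci of $N_{\xi_1},\dots,N_{\xi_r}$, and to spread out from $R$ to a neighborhood of $x_0$.
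\end{proof}

\section{Global sprays and approximation}\label{sec:global}

We first pass from local to global sprays by Gromov's rescaling argument \cite[3.5.B]{Gro}.

\begin{lemma}\label{lem:global}
Let $X$ be a smooth variety that is elliptic up to covers, and let $m\ge1$. There are a cover $\pi\colon X'\to X$ of degree prime to $m$, finitely many line bundles $L_i$ on $X$, homomorphisms $\xi_i\colon L_i\to T_X$ whose images span $T_X$, and sprays $s_i\colon\pi^*L_i\to X$ over $\pi$ with velocities $\pi^*\xi_i$.
\end{lemma}

\begin{proof}
Cover $X$ by finitely many affine open sets $U=X\setminus D$ as in the definition, where $D$ is a divisor. We may assume that each $U'\to U$ is given by a monic equation in $U\times\A^1$. For large $\mu$, this equation defines a cover of $X$ in the total space of $\OO(\mu D)$. Let $X'$ be the fiber product of these covers over $X$.

Each of the given sprays pulls back to a spray $s\colon\pi^{-1}(U)\times\A^1\to X$. It suffices to extend $s$ to $\pi^*\OO(-\mu D)$ for large $\mu$. Let $\Spec\Lambda\subset X'$ be an affine open set on which $\pi^*D$ has an equation $\rho$, and which is mapped into an affine open set $V\subset X$. The set $s^{-1}(V)$ contains $\{1+tg\ne0\}$ for some $g\in\Lambda_\rho[t]$. There the coordinates of $s$ have the form
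\[
 \psi+\frac{tp}{(1+tg)^j},\qquad \psi\in\Lambda,\quad p\in\Lambda_\rho[t].
\]
After the substitution $t\mapsto\rho^\mu t$, both $tp$ and $tg$ lie in $\rho\Lambda[t]$. So $s$ becomes regular along $\rho=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:equiv}]
Theorem~\ref{thm:main} gives (a)$\Rightarrow$(b) and the assertion about complements. Lemma~\ref{lem:global} gives (b)$\Rightarrow$(c), and (c)$\Rightarrow$(d) is clear. Assume (d), and extend $k$ to an uncountable field. Every tangent space of $X$ is spanned by tangent vectors of rational curves. A rational curve through a very general point lies in a fiber of the maximal rationally connected fibration \cite[IV.5]{Kol}. So the base of that fibration is a point, which proves (a).

For the cone $Y=(L^{-1})^\times$ we adapt \cite[Lemma~4.1]{DKZ}. Let $s\colon U'\times\PP^1\to X$ be given by Theorem~\ref{thm:main}, with velocity $\xi$. After shrinking $U$, we have $s^*L^{-1}\simeq\OO(-e)$ over each component of $U'$, with $e>0$. Hence $s$ lifts to a morphism $\Phi\colon U'\times(\A^2\setminus\{0\})\to Y$, homogeneous of degree $e$. Write the points of $Y\times_XU'$ as $\lambda\Phi(z,1,0)$. For any regular function $h$ on $Y\times_XU'$, the formula
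\[
 t\longmapsto\lambda\Phi(z,1+ht,t)
\]
defines a spray whose velocity lifts $\xi$. Changing $h$ adds an arbitrary multiple of the Euler field. So every lift of $\xi$ to $Y|_U$ occurs as a velocity. The lifts of a frame of $T_U$ generate the tangent bundle of $Y|_U$.
\end{proof}

The direct part of the next proof applies to every smooth quasiprojective complex variety that is elliptic up to covers. It follows the method of Gromov and Forstneri\v c \cite{Gro,For}, with a Newton iteration in place of the lifting of homotopies. The iteration works because the velocities are the same on all sheets.

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
Choose an embedding $X\subset\PP^N$ which is an affine morphism. Let $J$ be the variety of pairs consisting of a point of $X$ and a hyperplane not containing it. Then $J$ is smooth and affine, and $q\colon J\to X$ is a torsor under a vector bundle.

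We lift the homotopy to $J$. The morphism $f_0$ has a regular lift $\tilde f_0$, since $S$ is affine. Each $f_{t_0}$ has a holomorphic lift on a Stein neighborhood of $K$. The same family of hyperplanes lifts $f_t$ near $K$ for $t$ close to $t_0$. A partition of unity in $t$ combines these lifts, in the affine fibers of $q$, into a homotopy $\tilde f_t$ starting at $\tilde f_0$. Let $E\subset J$ be the compact union of the sets $\tilde f_t(K)$.

Next we lift the sprays of Lemma~\ref{lem:global}. Put $J'=J\times_XX'$. Let $\zeta$ be a vector field on $J$ such that $dq(\zeta)=\xi_i(\lambda)$ for some $i$ and some section $\lambda$ of $q^*L_i$. The pullback of the torsor $J$ by $(z,t)\mapsto s_i(t\lambda(z))$ is trivial, as $J'\times\A^1$ is affine. Its section over $\{t^2=0\}$ defined by $\zeta$ therefore extends. Such vector fields generate $T_J$. We obtain sprays
\[
 \tilde s_1,\dots,\tilde s_r\colon J'\times\A^1\longrightarrow J
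\]
whose velocities are pullbacks of vector fields $\zeta_1,\dots,\zeta_r$ generating $T_J$. Embed $J$ as a closed subvariety of a vector space. Choose linear forms $\ell_i(z)$ on this space, regular in $z\in J$, such that $\sum_i\ell_i(z)(v)\zeta_i(z)=v$ for $v\in T_zJ$.

There is $\delta_0>0$ with the following property. Let $z^*\in E$, $z_0\in J$ and $t_i\in\CC$ satisfy
\[
 |z_0-z^*|\le\delta\le\delta_0,\qquad
 |t_i-\ell_i(z_0)(z^*-z_0)|\le\delta^2.
\]
Put $z_i=\tilde s_i(z'_{i-1},t_i)$, where $z'_{i-1}\in J'$ is \emph{any} point over $z_{i-1}$. Then
\begin{equation}\label{eq:newton}
 |z_r-z^*|\le\delta/2 .
\end{equation}
Indeed, $J'\to J$ is proper, so Taylor's formula gives $z_r=z_0+\sum t_i\zeta_i(z_0)+O(\delta^2)$ uniformly. Also $z^*-z_0$ is within $O(\delta^2)$ of $T_{z_0}J$. Hence $z_r-z^*=O(\delta^2)$.

Say that $\tilde f_t$ is \emph{$\delta$-approximable} if there are a cover $\pi\colon S'\to S$ of degree prime to $m$ and a morphism $F\colon S'\to J$, algebraically homotopic to $\tilde f_0\circ\pi$, with $|F-\tilde f_t\circ\pi|\le\delta$ on $\pi^{-1}(K)$. Suppose that this holds with $0<\delta\le\delta_0$. The set $\pi^{-1}(K)$ is compact and holomorphically convex in the affine scheme $S'$. By the Oka--Weil theorem, there are regular functions $t_i$ on $S'$ that are within $\delta^2$ of $\ell_i(F)(\tilde f_t\circ\pi-F)$ on this set. Starting from $S_0=S'$ and $F_0=F$, define
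\[
 S_i=S_{i-1}\times_{F_{i-1},J}J',\qquad
 F_i=\tilde s_i(\pr_{J'},t_i)\colon S_i\longrightarrow J.
\]
Each $S_i\to S_{i-1}$ is a cover of degree prime to $m$. Scaling $t_i$ shows that $F_i$ is algebraically homotopic to the pullback of $F_{i-1}$. By \eqref{eq:newton}, the map $\tilde f_t$ is $\delta/2$-approximable.

Subdivide $[0,1]$ so that consecutive maps $\tilde f_t$ differ by at most $\delta_0/2$ on $K$. By induction they are all $\delta_0/2$-approximable. Iterating once more, $\tilde f_1$ is $\delta$-approximable for every $\delta>0$. Composition with $q$ proves the direct assertion.

For the converse, take $S=K$ to be a point. The property says that the points joined to a given point by chains of rational curves are dense in $X$. For a very general point they form a fiber of the maximal rationally connected fibration, which is closed. So $X$ is rationally connected.
\end{proof}

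\section{Ellipticity and retract rationality}\label{sec:retract}

Let $X$ be a smooth projective variety of dimension $n\ge1$, and put $K=k(X)$. Choose a hypersurface in $\A^{n+1}$ birational to $X$, and let $A$ be the local ring of $\A^{n+1}$ at its generic point. This is a discrete valuation ring with residue field $K$. Let $\varpi$ be a uniformizer. A lift of the generic point from $X(K)$ to $X(A)$ is a rational retraction of $\A^{n+1}$ onto the hypersurface. So the existence of such a lift implies that $X$ is retract rational.

\begin{proposition}\label{prop:lift}
Suppose that all smooth projective varieties stably birational to $X$ are algebraically elliptic. Let $h\colon\PP^1_K\to X$ be a morphism. If $h(0)$ lifts to $X(A)$, then so does $h(1)$.
\end{proposition}

\begin{proof}
We construct a model on which $h$ is contracted to a smooth point, and then use a spray to change the direction in which an $A$-point approaches it.

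Choose an affine open set $U\subset X$ containing $h(0)$ and $h(1)$, with an \'etale map $\phi\colon U\to\A^n$. Use $b/a$ as the coordinate on $\PP^1$. Choose a nonconstant form $\Delta\in A[a,b]$ such that $\Delta(1,0)$ and $\Delta(1,1)$ are units and $h$ maps $\{\Delta\ne0\}\subset\PP^1_K$ into $U$. Let $\psi$ run through a finite set of generators of $\OO(U)$. Lift $\psi\circ h$ and the components of $\phi\circ h$ to elements $\tilde\psi$ and $\tilde\phi$ of degree zero in $A[a,b]_\Delta$.

Put $S=A[a,b,v_1,\dots,v_n]$, $\fa=(\varpi,v)$, and
\[
 H=\{p\in U:\phi(p)=\tilde\phi+v\}\subset U\times\Spec S_\Delta .
\]
This scheme is \'etale over $S_\Delta$, and $h$ defines a point of it modulo $\fa$. It is isomorphic to $U\times\Spec A[a,b]_\Delta$, so its function field $F$ is purely transcendental over $k(X)$. Let $\mu$ be given by Lemma~\ref{lem:rescale} for the functions $\psi(p)-\tilde\psi$, which vanish at $h$. Let $O$ be the localization of
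\[
 A[a,b,\tau,v'_1,\dots,v'_n]/(\varpi-\Delta^\mu\tau)
\]
at $(a,b,\tau,v')$. It is a regular local ring with these parameters and with residue field $K$. The substitution $v=\Delta^\mu v'$ identifies $\Frac O$ with $\Frac S$.

Apply the lemma to the henselization $O^h$ and $\fb=(\tau,v')$. It gives a point $p\in H(O^h_\Delta)$, and hence an embedding $F\subset\Frac O^h$. Since $O$ is normal, $O_1=O^h\cap F$ is a local ring essentially \'etale over $O$ with residue field $K$; see \cite[Chapter~X]{Ray}. By the lemma,
\begin{equation}\label{eq:close}
 \psi(p)-\tilde\psi\in\fm_{O_1}.
\end{equation}
In particular, $p$ defines a morphism $\Spec O_1[1/\Delta]\to H$. It is flat and birational, hence an isomorphism on local rings. By resolution of singularities, $O_1=\OO_{Y,o}$ for a point $o$ of a smooth projective variety $Y$ with function field $F$. By hypothesis, $Y$ is algebraically elliptic.

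Let $x\in U(A)$ lift $h(0)$. For every $N$ there is a local $k$-endomorphism $\nu$ of $A$ that induces the identity on $K$ and satisfies $\nu(\varpi)\in\varpi^NA$. To obtain it, send the coordinates of $\A^{n+1}$ to elements of $A$ approximating their images in a coefficient field of $\widehat A$. Define $\beta\colon O\to A$ by
\begin{gather*}
 \beta|_A=\nu,\qquad \beta(a)=\varpi,\qquad \beta(b)=0,\\
 \beta(\tau)=\frac{\nu(\varpi)}{\beta(\Delta)^\mu},\qquad
 \beta(v')=\frac{\nu\bigl(\phi(x)-\tilde\phi(1,0)\bigr)}{\beta(\Delta)^\mu}.
\end{gather*}
For $N>\mu\deg\Delta$ this is a local homomorphism inducing the identity on $K$. It extends to $\beta_1\colon O_1\to\widehat A$.

By \eqref{eq:close}, the point $\beta_1(p)$ lies in $U(\widehat A)$ and reduces to $h(0)$. It has the same image under $\phi$ as $\nu(x)$, so it equals $\nu(x)$. The corresponding point of $H$ is thus defined over $\Frac A$. Since $p$ identifies local rings, $\beta_1$ takes values in $\widehat A\cap\Frac A=A$. We have obtained a point $y\in Y(A)$ reducing to $o$.

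Pull back a dominating spray on $Y$ by $y$, to get $s\colon\A^r_A\to Y$ with $s(0)=y$. For $e\in A^r$, the point $s(\varpi e)$ has the same reduction as $y$. It is therefore a local homomorphism $\beta_e\colon O_1\to A$ inducing the identity on $K$. The forms $da$ and $db$ are independent at $o$ and the spray is dominating. So we can choose $e$ such that
\[
 \beta_e(a)\equiv\beta_e(b)\equiv\varpi\pmod{\varpi^2}.
\]
Then $\beta_e(\Delta)\ne0$, and $\beta_e(\tilde\psi)$ is an element of $A$ reducing to $\psi(h(1))$. By \eqref{eq:close}, the point $\beta_e(p)$ lies in $U(A)$ and lifts $h(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:retract}]
Retract rationality is a stable birational invariant. For smooth projective varieties it implies $\A^1$-connectedness \cite{AM} and algebraic ellipticity \cite{Ban,Kal}.

Conversely, suppose that $X$ satisfies both conditions. The generic point in $X(K)$ is joined to a point of $X(k)$ by a chain of rational curves over $K$. The latter point lifts to $X(A)$. Applying Proposition~\ref{prop:lift} along the chain, we see that the generic point lifts as well. Hence $X$ is retract rational.
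\end{proof}

\end{document}
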